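\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title{Optimal Salem sets without short linear relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
For all $d\ge 1$ and $q\ge 2$ we construct a Salem set in $\R^d$ of dimension $2d/q$ in which no $q$ distinct points satisfy a non trivial linear relation with integer coefficients. This dimension is the largest possible, and it closes the gap left by the constructions of K\"orner and Denson, which have dimension $d/(q-1)$.
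\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge 1$ and $q\ge 2$ be integers. A set $E\subset\R^d$ is called \emph{$q$-independent} if
\[
 m_1x_1+\cdots+m_sx_s\notin\Z^d
\]
whenever $1\le s\le q$, the points $x_1,\dots,x_s\in E$ are distinct and $m_1,\dots,m_s$ are non zero integers. Clearing denominators, we may replace $\Z^d$ by $\Q^d$ in this definition.

The \emph{Fourier dimension} $\dim_FE$ of a compact set $E$ is the supremum of the numbers $\beta\in[0,d]$ such that $E$ supports a probability measure $\mu$ with $|\widehat\mu(\xi)|\ll|\xi|^{-\beta/2}$. Here $\widehat\mu(\xi)=\int e(-\xi\cdot x)\,d\mu(x)$ and $e(t)=e^{2\pi it}$. The Fourier dimension never exceeds the Hausdorff dimension \cite{Mat}, and $E$ is a \emph{Salem set} when the two coincide. We are interested in
\[
 \beta_d(q)=\sup\{\dim_FE:\ E\subset\R^d\text{ is compact and $q$-independent}\}.
\]

A large Hausdorff dimension forces no relation at all, since M\'ath\'e \cite{Ma} found rationally independent compact subsets of $\R$ of dimension $1$. Fourier decay does force relations. If $\widehat\mu\in L^q$, then the $q$-fold convolution of $\mu$ has a continuous density, and it follows easily that $\beta_d(q)\le 2d/q$ (see \cite[Lemma 2.3]{Ko} and \cite[Proposition 3.14]{Mat}). For $d=1$ and $q\ge3$, Liang and Pramanik \cite{LP} showed that the relation can even be taken translation invariant.

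In the other direction, K\"orner \cite[Theorem 2.4]{Ko} proved that $\beta_1(q)\ge 1/(q-1)$, and Denson \cite[Theorem 3.1]{De} extended this to every $d$. Both constructions are random. The known bounds were therefore
\begin{equation}\label{eq:gap}
 \frac d{q-1}\le\beta_d(q)\le\frac{2d}q.
\end{equation}
They differ for every $q\ge 3$, and closing the gap is left as an open problem in \cite{De}. Some particular equations can be avoided by larger sets: see \cite{Sh} for three term progressions and \cite{LP,Cr} for other translation invariant equations.

We show that the upper bound in \eqref{eq:gap} is the true value. The coefficients do not have to be integers. By a \emph{linear equation of length $s$} we mean an equation
\begin{equation}\label{eq:equation}
 A_1x_1+\cdots+A_sx_s=b\qquad(A_1,\dots,A_s\in GL_d(\R),\ b\in\R^d),
\end{equation}
and we say that $E$ \emph{avoids} it if it has no solution in distinct points of $E$.

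\begin{thm}\label{thm:main}
Let $d\ge1$ and $q\ge2$, and let a countable family of linear equations of length at most $q$ be given. There is a probability measure $\mu$ on $[0,1]^d$ with
\[
 |\widehat\mu(\xi)|\ll|\xi|^{-d/q}(\log|\xi|)^3\qquad(|\xi|\ge2)
\]
whose support avoids every equation of the family and is a Salem set of dimension $2d/q$.
\end{thm}

The theorem determines three thresholds. Recall that $E$ is a \emph{$B_h$ set} (a Sidon set if $h=2$) when a sum of $h$ elements of $E$ determines the summands up to order.

\begin{cor}\label{cor:main}
Let $d\ge 1$ and $q,h\ge 2$. The largest Fourier dimension of a compact set $E\subset\R^d$ is
\begin{itemize}
\item[i)] $2d/q$, if $E$ is required to be $q$-independent;
\item[ii)] $2d/q$, if the $q$-fold sumset $E+\cdots+E$ is required to have empty interior;
\item[iii)] $d/h$, if $E$ is required to be a $B_h$ set.
\end{itemize}
In each case the maximum is attained by a Salem set.
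\end{cor}

We replace randomness by unique factorization. This is how Bose and Chowla \cite{BC} built dense finite $B_h$ sets, and their sets have small Fourier coefficients \cite{Kat}. Discrete logarithms of irreducible polynomials were used in the same spirit by Cilleruelo \cite{Ci} and, together with equidistribution results, by Pilatte \cite{Pi}.

However, a subset of $\Z/N\Z$ with small Fourier coefficients and no vanishing sum is not enough for our purpose. If its points are thickened to intervals much shorter than $1/N$, the resulting measure has a large Fourier coefficient at the frequency $N$. If they are thickened to length $1/N$, rounding may create vanishing sums. So the sums must stay away from all the \emph{neighbours} of zero. Logarithms of primes \cite{Ru} and arguments of Gaussian primes \cite[\S2]{CT} are separated in this stronger sense, but square root cancellation is not known for them. We obtain both properties over a fixed finite field, by taking logarithms to a base that is a polynomial of degree one. The neighbours of zero are then logarithms of rational functions of bounded degree. When $d>1$, the Frobenius conjugates of the base supply the other coordinate directions.

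We do not determine the best power of the logarithm in Theorem \ref{thm:main}. By Proposition \ref{prop:upper} it cannot be smaller than $-1/q$. Nor do we treat the uncountable families of equations that are also allowed in \cite{De}.

\section{The discrete logarithms}\label{sec:logs}

We fix a prime $p\equiv1\pmod d$ and an element $\zeta\in\F_p^*$ of order $d$. For a large integer $k$ we put
\[
 L=p^k,\qquad D=dk,\qquad \K=\F_{L^d}=\F_{p^D},\qquad N=|\K^*|=L^d-1.
\]
Implied constants may depend on $d$, $q$ and $p$, but never on $k$.

The only deep result we need is the following consequence of Weil's theorem (see \cite[Chapter 4]{Ro} or \cite[\S2]{Wa}). Let $\vartheta$ have degree $\Delta$ over a finite field $\F_r$, and let $\chi$ be a non trivial multiplicative character of $\F_r(\vartheta)$, with $\chi(0)=0$. Then for every $m\ge1$
\begin{equation}\label{eq:weil}
 \Bigl|\sum_{\substack{f\in\F_r[T]\text{ monic}\\ \deg f=m}}\Lambda(f)\chi(f(\vartheta))\Bigr|\le(\Delta-1)\,r^{m/2}.
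\end{equation}
Here $\Lambda(f)=\deg P$ if $f$ is a power of a monic irreducible polynomial $P$, and $\Lambda(f)=0$ otherwise.

First we choose the base. The next lemma is a case of the known fact that lines in large finite fields contain primitive elements \cite{Ca,Co}, and we include the short proof. The action of Frobenius on an element $\theta$ of this kind is familiar from discrete logarithm algorithms in Kummer extensions \cite{Jo}.

\begin{lem}\label{lem:base}
If $k$ is large enough, there is $\theta\in\K$ such that $\theta^L=\zeta\theta$ and $1+\theta$ generates $\K^*$.
\end{lem}

\begin{proof}
If $d=1$, every $\theta\in\K$ satisfies the first condition, so we assume $d\ge2$. The $(L-1)$-th powers in $\K^*$ form the subgroup of order $1+L+\cdots+L^{d-1}$, which is a multiple of $d$. Hence there is $\theta_0\in\K^*$ with $\theta_0^L=\zeta\theta_0$. Its conjugates over $\F_L$ are the $d$ distinct elements $\zeta^i\theta_0$, so $\theta_0^{-1}$ has degree $d$ over $\F_L$. In particular $1+a\theta_0\ne0$ for all $a\in\F_L$. For a non trivial character $\chi$ of $\K^*$, the case $r=L$, $m=1$ of \eqref{eq:weil} gives
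\[
 \Bigl|\sum_{a\in\F_L}\chi(1+a\theta_0)\Bigr|=\Bigl|\sum_{a\in\F_L}\chi(\theta_0^{-1}+a)\Bigr|\le d\sqrt L.
\]
Consider the function
\[
 F(z)=\prod_{\ell\mid N}\Bigl(1-\frac1{\ell-1}\sum_{\chi\text{ of order }\ell}\chi(z)\Bigr)\qquad(z\in\K^*),
\]
where $\ell$ runs over the prime divisors of $N$, say $w$ in number. The factor indexed by $\ell$ vanishes on the $\ell$-th powers, so $F$ is supported on the generators. Expanding the product, we see that $F-1$ is a linear combination of non trivial characters, and that the absolute values of the coefficients add up to less than $2^w$. Therefore
\[
 \Bigl|\sum_{a\in\F_L}F(1+a\theta_0)\Bigr|\ge L-2^wd\sqrt L.
\]
The divisor bound gives $2^w=L^{o(1)}$, so the right side is positive for large $k$. We take $\theta=a\theta_0$ with $F(1+a\theta_0)\ne0$.
\end{proof}

We fix such a $\theta$ and write $\gamma=1+\theta$. Since $\gamma$ generates $\K^*$, the element $\theta$ has degree $D$ over $\F_p$. Also $\gamma^{L^i}=1+\zeta^i\theta$. Thus we have a surjective homomorphism $\Phi:\Z^d\to\K^*$, with the two expressions
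\begin{equation}\label{eq:Phi}
 \Phi(v_0,\dots,v_{d-1})=\gamma^{v_0+v_1L+\cdots+v_{d-1}L^{d-1}}=\prod_{i=0}^{d-1}(1+\zeta^i\theta)^{v_i}.
\end{equation}

Let $n=\lfloor(D-1)/q\rfloor-d-1$. For large $k$ we have
\begin{equation}\label{eq:n}
 n\ge2,\qquad q(n+1)+qd<D,\qquad p^n\asymp L^{d/q}.
\end{equation}
We denote by $\PP_m$ the set of monic irreducible polynomials of degree $m$ in $\F_p[T]$, and we define
\[
 R=\Bigl\{\frac{P(\theta)}{Q(\theta)}:\ P\in\PP_n,\ Q\in\PP_{n+1}\Bigr\}\subset\K^*,\qquad S=\Phi^{-1}(R)\subset\Z^d.
\]
The values $P(\theta)$ and $Q(\theta)$ are non zero because $n+1<D$. Distinct pairs $(P,Q)$ give distinct quotients, because $2n+1<D$ and so $P(\theta)Q'(\theta)=P'(\theta)Q(\theta)$ implies $PQ'=P'Q$. Hence
\begin{equation}\label{eq:size}
 |R|=|\PP_n|\,|\PP_{n+1}|\le p^{2n+1}\ll L^{2d/q}.
\end{equation}
Spending two primes on each element lets us treat odd and even $q$ together. A similar device appears in Alon's triangle free graphs \cite{Al}.

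\begin{lem}\label{lem:sep}
If $1\le s\le q$ and $v^{(1)},\dots,v^{(s)}\in S$, not necessarily distinct, then
\[
 \|v^{(1)}+\cdots+v^{(s)}\|_\infty>q.
\]
\end{lem}

\begin{proof}
Suppose that the sum $v=(v_0,\dots,v_{d-1})$ satisfies $\|v\|_\infty\le q$, and write $\Phi(v^{(j)})=P_j(\theta)/Q_j(\theta)$. By \eqref{eq:Phi}, the two polynomials
\[
 P_1\cdots P_s\prod_{i:\,v_i<0}(1+\zeta^iT)^{-v_i}\qquad\text{and}\qquad Q_1\cdots Q_s\prod_{i:\,v_i>0}(1+\zeta^iT)^{v_i}
\]
of $\F_p[T]$ take the same value at $\theta$. Their degrees are at most $q(n+1)+qd<D$, so they are equal. But the first has an irreducible factor of degree $n\ge2$, while every irreducible factor of the second has degree $1$ or $n+1$.
\end{proof}

\begin{lem}\label{lem:char}
Every non trivial character $\chi$ of $\K^*$ satisfies
\[
 \frac1{|R|}\Bigl|\sum_{z\in R}\chi(z)\Bigr|\ll L^{-d/q}(\log L)^2.
\]
\end{lem}

\begin{proof}
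Let $m\in\{n,n+1\}$. The sum of $\Lambda(f)$ over the monic $f\in\F_p[T]$ of degree $m$ is $p^m$. The reducible ones contribute at most $\sum_{j\le m/2}p^j\le2p^{m/2}$. Using \eqref{eq:weil} with $r=p$ and $\vartheta=\theta$, we get
\[
 m|\PP_m|\ge p^m-2p^{m/2},\qquad m\Bigl|\sum_{P\in\PP_m}\chi(P(\theta))\Bigr|\le(D+1)p^{m/2}.
\]
So the mean of $\chi(P(\theta))$ over $\PP_m$ is $O(Dp^{-m/2})$. The mean of $\chi$ over $R$ is the mean over $\PP_n$ times the conjugate of the mean over $\PP_{n+1}$. It is therefore $O(D^2p^{-n})$, and \eqref{eq:n} completes the proof.
\end{proof}

Taking $d=1$ and $p=2$, and reducing $S$ modulo $N$, we obtain from the last two lemmas a finite version of Theorem \ref{thm:main}.

\begin{thm}
Let $N=2^k-1$ with $k$ large. There is a non empty set $\A\subset\Z/N\Z$ such that no sum of $s$ of its elements, $1\le s\le q$, is one of $0,\pm1,\dots,\pm q$, and
\[
 \Bigl|\sum_{x\in\A}e(ax/N)\Bigr|\ll|\A|\,N^{-1/q}(\log N)^2\qquad(a\not\equiv0\bmod N).
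\]
\end{thm}

\section{Proof of Theorem \ref{thm:main}}

The measure will be an infinite product of densities living at very different scales, as in Kaufman's construction \cite{Kau}. Following \cite{Ke,Ko,De}, we deal with one equation and one location of the unknowns at a time.

We measure Fourier decay with the norm
\[
 \|f\|_*=\sup_{\xi\in\R^d}\frac{|\widehat f(\xi)|}{W(\xi)},\qquad W(\xi)=(2+|\xi|)^{-d/q}\bigl(\log(2+|\xi|)\bigr)^3.
\]
It is finite for every $f\in C_c^\infty(\R^d)$. The weight $W$ is bounded, and $W(0)<1/2$. The factors of the product are given by the next lemma, which is proved in \S\ref{sec:block}.

\begin{lem}\label{lem:block}
For every large $L=p^k$ there is a smooth function $g_L:\R^d\to[0,\infty)$, and these functions have the following properties.
\begin{itemize}
\item[i)] If $1\le s\le q$ and $y_1,\dots,y_s\in\supp g_L$, then $y_1+\cdots+y_s\ne0$.
\item[ii)] The set $[0,1]^d\cap\supp g_L$ is covered by $O(L^{2d/q})$ cubes of side $2/L$.
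\item[iii)] For any fixed $\varphi\in C_c^\infty(\R^d)$, $A\in GL_d(\R)$ and $b\in\R^d$,
\[
 \lim_{L\to\infty}\bigl\|\varphi(x)\bigl(g_L(Ax-b)-1\bigr)\bigr\|_*=0.
\]
\end{itemize}
\end{lem}

\subsection{The construction}

We may assume that the given family is not empty. A \emph{task} consists of an equation \eqref{eq:equation} of the family, together with $s$ pairwise disjoint closed cubes $K_1,\dots,K_s$ with rational vertices. There are countably many tasks, and we arrange them in a sequence.

Let $f_0\ge0$ be a smooth function supported in $[0,1]^d$ with $\int f_0=1$. We define inductively smooth functions $f_t\ge0$ such that
\begin{equation}\label{eq:step}
 \supp f_t\subset\supp f_{t-1},\qquad\|f_t-f_{t-1}\|_*\le2^{-t}\qquad(t\ge1).
\end{equation}
The odd steps remove solutions, and the even steps control the Hausdorff dimension.

If $t=2i-1$, we consider the $i$-th task. We choose smooth functions $0\le u_j\le1$, for $1\le j\le s$, with pairwise disjoint compact supports and with $u_j=1$ on a neighbourhood of $K_j$. We set
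\[
 f_t(x)=f_{t-1}(x)\Bigl(1-\sum_{j=1}^su_j(x)+\sum_{j=1}^su_j(x)\,g_L(A_jx-b/s)\Bigr).
\]
This function is smooth and non negative. The difference $f_t-f_{t-1}$ is a sum of $s$ functions of the form considered in Lemma \ref{lem:block} iii), with $\varphi=f_{t-1}u_j$. So we can fix $L$ large enough for \eqref{eq:step} to hold.

On a neighbourhood of $K_j$ we have $f_t(x)=f_{t-1}(x)g_L(A_jx-b/s)$. Thus $x_j\in K_j\cap\supp f_t$ implies $A_jx_j-b/s\in\supp g_L$, and Lemma \ref{lem:block} i) gives
\begin{equation}\label{eq:avoid}
 A_1x_1+\cdots+A_sx_s\ne b\qquad(x_j\in K_j\cap\supp f_t,\ 1\le j\le s).
\end{equation}

If $t$ is even, we set $f_t=f_{t-1}g_{L_t}$, where $L_t\ge t$ is a power of $p$ large enough for \eqref{eq:step} to hold. This is again possible by Lemma \ref{lem:block} iii).

\subsection{The limit measure}

By \eqref{eq:step}, the functions $\widehat{f_t}$ converge uniformly, and
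\[
 |\widehat{f_t}(\xi)|\le(\|f_0\|_*+1)W(\xi),\qquad\Bigl|\int f_t-1\Bigr|\le W(0)<\frac12.
\]
The positive measures $f_t\,dx$ are all supported in $[0,1]^d$. Hence they converge weakly to a measure of mass at least $1/2$ whose Fourier transform is $O(W)$. Let $\mu$ be this measure divided by its mass, and let $E=\supp\mu$. Then $\mu$ has the required decay, and $E\subset\supp f_t$ for every $t$.

Suppose that distinct points $x_1,\dots,x_s\in E$ solve an equation of the family. We can enclose them in pairwise disjoint closed cubes with rational vertices. The equation and these cubes form a task, and the corresponding instance of \eqref{eq:avoid} is contradicted. So $E$ avoids the whole family.

Finally, for each even $t$, Lemma \ref{lem:block} ii) shows that $E$ is covered by $O(L_t^{2d/q})$ cubes of side $2/L_t$. Since $L_t\to\infty$, the Hausdorff dimension of $E$ is at most $2d/q$. The decay of $\widehat\mu$ gives $\dim_FE\ge2d/q$. Hence both dimensions are equal to $2d/q$. \qed

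\section{Proof of Lemma \ref{lem:block}}\label{sec:block}

We fix a smooth function $\omega\ge0$, supported in $[-1,1]^d$, such that
\begin{equation}\label{eq:unity}
 \sum_{v\in\Z^d}\omega(y-v)=1\qquad(y\in\R^d).
\end{equation}
For example, we can convolve the indicator function of $[-\frac12,\frac12)^d$ with a smooth probability density supported in $[-\frac12,\frac12]^d$. With the notation of \S\ref{sec:logs}, we define
\[
 g_L(x)=\frac N{|R|}\sum_{v\in S}\omega(Lx-v).
\]

\subsection{The support}

If $y\in\supp g_L$, there is $v\in S$ with $\|Ly-v\|_\infty\le1$. If $s\le q$ such points had sum zero, the sum of the corresponding vectors $v$ would have norm at most $q$. This contradicts Lemma \ref{lem:sep}, and i) follows.

When $v$ runs over an integer translate of $\{0,\dots,L-1\}^d$, the exponent of $\gamma$ in \eqref{eq:Phi} runs once over $N+1$ consecutive integers. Such a translate therefore contains at most $2|R|$ points of $S$. The cube $L^{-1}(v+[-1,1]^d)$ meets $[0,1]^d$ only if $v\in[-1,L+1]^d$, and these $v$ are covered by $2^d$ translates. So ii) follows from \eqref{eq:size}.

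\subsection{The spectrum}

Let
\[
 \alpha=\frac1N(1,L,\dots,L^{d-1}),\qquad\Gamma=\Z\alpha+\Z^d.
\]
The lattice $\Gamma$ is the disjoint union of the cosets $a\alpha+\Z^d$ with $0\le a<N$.

\begin{lem}\label{lem:lattice}
Any two distinct points of $L\Gamma$ are at distance at least $1/2$.
\end{lem}

\begin{proof}
Every $\lambda=(\lambda_0,\dots,\lambda_{d-1})\in\Gamma$ satisfies $L\lambda_i-\lambda_{i+1}\in\Z$ for all $i$, with indices taken modulo $d$. Indeed, this holds on $\Z^d$, and it holds for $\alpha$ because $L^d-1=N$. If $\|\lambda\|_\infty<1/(2L)$, these integers have absolute value less than $1$, so they vanish. Going around the cycle we get $\lambda_i=L^d\lambda_i$ for all $i$, and thus $\lambda=0$.
\end{proof}

\begin{lem}\label{lem:series}
There are coefficients $c_\lambda\ll L^{-d/q}(\log L)^2$ such that
\[
 g_L(x)-1=\sum_{\lambda\in\Gamma\setminus\Z^d}c_\lambda\,\widehat\omega(\lambda)\,e(L\lambda\cdot x),
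\]
and the series converges absolutely.
\end{lem}

\begin{proof}
Let $\chi_a$ be the character of $\K^*$ with $\chi_a(\gamma)=e(a/N)$. By \eqref{eq:Phi} we have $\chi_a(\Phi(v))=e(a\alpha\cdot v)$. Orthogonality of characters gives
\[
 \frac N{|R|}\mathbf 1_S(v)=\sum_{a=0}^{N-1}c(a)\,e(a\alpha\cdot v),\qquad c(a)=\frac1{|R|}\sum_{z\in R}\overline{\chi_a(z)}.
\]
We insert this in the definition of $g_L$. By \eqref{eq:unity}, the term $a=0$ contributes exactly $1$. For the other terms, Poisson summation gives
\[
 \sum_{v\in\Z^d}e(a\alpha\cdot v)\,\omega(Lx-v)=\sum_{\lambda\in a\alpha+\Z^d}\widehat\omega(\lambda)\,e(L\lambda\cdot x).
\]
We put $c_\lambda=c(a)$ for $\lambda\in a\alpha+\Z^d$. The bound for $c_\lambda$ is Lemma \ref{lem:char}, and the series converges absolutely because $\widehat\omega$ decays rapidly.
\end{proof}

\subsection{Estimate of the Fourier transform}

We first prove iii) when $A$ is the identity and $b=0$. Let $F=\varphi\cdot(g_L-1)$. By Lemma \ref{lem:series},
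\[
 |\widehat F(\xi)|\ll L^{-d/q}(\log L)^2\sum_{\lambda\in\Gamma}|\widehat\omega(\lambda)|\,|\widehat\varphi(\xi-L\lambda)|.
\]
Since $1+|\xi|/L\le(1+|\lambda|)(1+|\xi-L\lambda|)$, we have
\[
 |\widehat\omega(\lambda)|\ll(1+|\lambda|)^{-d}\le(1+|\xi|/L)^{-d}(1+|\xi-L\lambda|)^d.
\]
Moreover $|\widehat\varphi(\eta)|\ll_\varphi(1+|\eta|)^{-2d-1}$. By Lemma \ref{lem:lattice}, the sum $\sum_{\lambda\in\Gamma}(1+|\xi-L\lambda|)^{-d-1}$ is bounded uniformly in $\xi$ and $L$. Therefore
\begin{equation}\label{eq:F}
 |\widehat F(\xi)|\ll_\varphi L^{-d/q}(\log L)^2(1+|\xi|/L)^{-d}.
\end{equation}

We compare this with the lower bound
\begin{equation}\label{eq:W}
 W(\xi)\gg L^{-d/q}(\log L)^3(1+|\xi|/L)^{-d}.
\end{equation}
If $2+|\xi|\le L$, then \eqref{eq:W} holds because the function $t^{-d/q}(\log t)^3$ is positive, continuous and eventually decreasing on $[2,\infty)$. If $2+|\xi|>L$, it follows from $\log(2+|\xi|)>\log L$ and $2+|\xi|\le L(1+|\xi|/L)$. Together, \eqref{eq:F} and \eqref{eq:W} give
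\[
 \|\varphi\cdot(g_L-1)\|_*\ll_\varphi\frac1{\log L}.
\]

For general $A$ and $b$, the function in iii) is $F(Ax-b)$, where now
\[
 F(y)=\varphi\bigl(A^{-1}(y+b)\bigr)\bigl(g_L(y)-1\bigr).
\]
The Fourier transform of $F(Ax-b)$ has modulus $|\det A|^{-1}|\widehat F(A^{-\top}\xi)|$, and $W(A^{-\top}\xi)\ll_AW(\xi)$. So its norm is $\ll_A\|F\|_*$, which tends to zero by the case already proved. \qed

\section{Proof of Corollary \ref{cor:main}}

We apply Theorem \ref{thm:main} to all the equations $m_1x_1+\cdots+m_sx_s=b$ with $1\le s\le q$, $m_j\in\Z\setminus\{0\}$ and $b\in\Q^d$. This gives a $q$-independent Salem set $E$ of dimension $2d/q$. A sum of $q$ elements of $E$ is a combination of at most $q$ distinct points with positive integer coefficients. So the $q$-fold sumset misses $\Q^d$, and it has empty interior. When $q=2h$, a non trivial equality between two sums of $h$ elements would give, after collecting terms, a forbidden relation. So in that case $E$ is a $B_h$ set of dimension $d/h$.

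The upper bounds use only standard arguments, which we include for completeness. If $\dim_FE>2d/q$, then $E$ supports a probability measure with $\widehat\mu\in L^q$. It is thus enough to prove the following.

\begin{prop}\label{prop:upper}
Let $\mu$ be a probability measure with compact support $E\subset\R^d$, and suppose that $\widehat\mu\in L^q$ for an integer $q\ge2$. Then the set of sums of $q$ distinct elements of $E$ has non empty interior, and so $E$ is not $q$-independent. If $q=2h$ with $h\ge2$, then $E$ is not a $B_h$ set.
\end{prop}

\begin{proof}
The $q$-fold convolution of $\mu$ has a continuous density, so $E$ is infinite. We choose non negative $u_1,\dots,u_q\in C_c^\infty(\R^d)$, with pairwise disjoint supports, such that the measures $\mu_j=u_j\mu$ are non zero. By Young's inequality, $\widehat{\mu_j}=\widehat{u_j}*\widehat\mu\in L^q$. Hence $\mu_1*\cdots*\mu_q$ has an integrable Fourier transform, and so it has a non zero continuous density. It follows that $\supp\mu_1+\cdots+\supp\mu_q$ contains an open set, and in particular a point of $\Q^d$.

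Now let $q=2h$, and suppose that $E$ is a $B_h$ set. Write $\widetilde\mu_j$ for the reflection of $\mu_j$ in the origin, and consider the symmetric measures
\[
 \rho=\mu_1*\widetilde\mu_1,\qquad\tau=(\mu_2*\widetilde\mu_2)^{*(h-1)}.
\]
Then $\widehat\rho\in L^h$ and $\widehat\tau\in L^{h/(h-1)}$. Both functions are continuous, non negative and positive at $0$, so $\int\widehat\rho\,\widehat\tau>0$.

A common point of $\supp\rho$ and $\supp\tau$ can be written as
\[
 x-x'=\sum_{i=1}^{h-1}(y_i-y_i')\qquad(x,x'\in\supp\mu_1,\ y_i,y_i'\in\supp\mu_2).
\]
Since $\supp\mu_1$ and $\supp\mu_2$ are disjoint, the $B_h$ property forces $x=x'$. Thus the supports of $\rho$ and $\tau$ meet only at $0$.

Let $\eta\in C_c^\infty(\R^d)$ be equal to $1$ near $0$, and put $\eta_\delta(x)=\eta(x/\delta)$. The measure $((1-\eta_\delta)\rho)*\tau$ has an integrable Fourier transform, and its support does not contain $0$. Its continuous density therefore vanishes at $0$, which means that
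\[
 \int\widehat\rho\,\widehat\tau=\int(\widehat{\eta_\delta}*\widehat\rho)\,\widehat\tau\le\|\widehat{\eta_\delta}*\widehat\rho\|_h\,\|\widehat\tau\|_{h/(h-1)}.
\]
As $\delta\to0$, the norm $\|\widehat{\eta_\delta}\|_1$ stays constant, while $\|\widehat{\eta_\delta}\|_h=\delta^{d(1-1/h)}\|\widehat\eta\|_h\to0$. Approximating $\widehat\rho$ in $L^h$ by integrable functions and applying Young's inequality, we get $\|\widehat{\eta_\delta}*\widehat\rho\|_h\to0$. This contradicts $\int\widehat\rho\,\widehat\tau>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} N. Alon, \emph{Explicit Ramsey graphs and orthonormal labelings}, Electron. J. Combin. 1 (1994), R12.

\bibitem{BC} R. C. Bose and S. Chowla, \emph{Theorems in the additive theory of numbers}, Comment. Math. Helv. 37 (1962/63), 141--147.

\bibitem{Ca} L. Carlitz, \emph{Distribution of primitive roots in a finite field}, Quart. J. Math. Oxford Ser. (2) 4 (1953), 4--10.

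\bibitem{Ci} J. Cilleruelo, \emph{Infinite Sidon sequences}, Adv. Math. 255 (2014), 474--486.

\bibitem{CT} J. Cilleruelo and R. Tesoro, \emph{Dense infinite $B_h$ sequences}, Publ. Mat. 59 (2015), 55--73.

\bibitem{Co} S. D. Cohen, \emph{Primitive elements on lines in extensions of finite fields}, Contemp. Math. 518 (2010), 113--127.

\bibitem{Cr} A. D. Cruz, \emph{Fourier dimension and translation invariant linear equations}, arXiv:2411.06302.

\bibitem{De} J. Denson, \emph{Large Salem sets avoiding nonlinear configurations}, arXiv:2110.09592.

\bibitem{Jo} A. Joux, \emph{Faster index calculus for the medium prime case. Application to 1175-bit and 1425-bit finite fields}, EUROCRYPT 2013, 177--193.

\bibitem{Kat} N. M. Katz, \emph{An estimate for character sums}, J. Amer. Math. Soc. 2 (1989), 197--200.

\bibitem{Kau} R. Kaufman, \emph{On the theorem of Jarn\'{\i}k and Besicovitch}, Acta Arith. 39 (1981), 265--267.

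\bibitem{Ke} T. Keleti, \emph{A 1-dimensional subset of the reals that intersects each of its translates in at most a single point}, Real Anal. Exchange 24 (1998/99), 843--844.

\bibitem{Ko} T. W. K\"orner, \emph{Fourier transforms of measures and algebraic relations on their supports}, Ann. Inst. Fourier 59 (2009), 1291--1319.

\bibitem{LP} Y. Liang and M. Pramanik, \emph{Fourier dimension and avoidance of linear patterns}, arXiv:2006.10941.

\bibitem{Ma} A. M\'ath\'e, \emph{Sets of large dimension not containing polynomial configurations}, Adv. Math. 316 (2017), 691--709.

\bibitem{Mat} P. Mattila, \emph{Fourier analysis and Hausdorff dimension}, Cambridge University Press, 2015.

\bibitem{Pi} C. Pilatte, \emph{A solution to the Erd\H{o}s--S\'ark\"ozy--S\'os problem on asymptotic Sidon bases of order 3}, Compos. Math. 160 (2024), 1418--1432.

\bibitem{Ro} M. Rosen, \emph{Number theory in function fields}, Graduate Texts in Mathematics 210, Springer, 2002.

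\bibitem{Ru} I. Z. Ruzsa, \emph{An infinite Sidon sequence}, J. Number Theory 68 (1998), 63--71.

\bibitem{Sh} P. Shmerkin, \emph{Salem sets with no arithmetic progressions}, Int. Math. Res. Not. (2017), 1929--1941.

\bibitem{Wa} D. Wan, \emph{Generators and irreducible polynomials over finite fields}, Math. Comp. 66 (1997), 1195--1212.

\end{thebibliography}

\end{document}
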